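\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
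\newcommand{\qf}{\mathfrak{q}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[A Gross--Zagier Formula for the Circle Pairing]{A Gross--Zagier Formula for the Mazur--Tate Circle Pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bertolini and Darmon conjectured a formula of Birch and Swinnerton-Dyer type for the Mazur--Tate circle pairing of an elliptic curve $E/\Q$ over a real quadratic field $K$. We prove this formula, with the analytic order of the Shafarevich--Tate group, up to torsion of order bounded independently of $K$. It follows from a formula of Gross--Kohnen--Zagier type, which expresses the circle pairing of two Heegner points through the integral of the modular parametrization along closed geodesics.
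\end{abstract}

\maketitle

\section{Introduction}

The N\'eron--Tate pairing of two points on an elliptic curve over a number field is the degree of an Arakelov divisor class. Mazur and Tate \cite{MT83} showed that the class itself is canonical. Over $\Q$ it is determined by its degree, which in analytic rank one is computed by the formula of Gross and Zagier \cite{GZ86}.

Over a real quadratic field $K$ the class carries more information. The Arakelov classes of degree zero form a compact group $\Cc$, an extension of the ideal class group by a circle. Let $E/\Q$ be an elliptic curve and let $E(K)^-$ be the group of points of trace zero. Then $E(Q)$ and $E(K)^-$ are orthogonal for the N\'eron--Tate pairing, and what remains is the \emph{circle pairing} $\langle\cdot,\cdot\rangle$ with values in $\Cc$.

Bertolini and Darmon \cite{BD04} found an analytic counterpart of this pairing. Let $N$ be the conductor of $E$, let $f$ be its newform, and put $\omega_f=2\pi i f(z)dz$. Fix a modular parametrization $\Phi:X_0(N)\to E$ with $\Phi(\infty)=0$, and a N\'eron differential $\omega_E$ with $\Phi^*\omega_E=c_\Phi\omega_f$, $c_\Phi>0$. Let $\Omega^+$ and $\Omega^-$ be the positive generators of the groups of real and imaginary parts of the periods of $\omega_E$, so that $2\Omega^+=\int_{E(\R)}|\omega_E|$. We obtain two maps $X_0(N)(\C)\to\R/\Z$,
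\[
u^+(z)=\frac{c_\Phi}{\Omega^+}\re\int_\infty^z\omega_f,\qquad
u^-(z)=\frac{c_\Phi}{\Omega^-}\im\int_\infty^z\omega_f .
\]
Let $D$ be the discriminant of $K$ and let $\varepsilon>1$ generate its totally positive units. Suppose that all primes dividing $N$ split in $K$. Each narrow ideal class gives a closed geodesic of length $2\log\varepsilon$ on $X_0(N)$, and each point $x$ of these parametrized geodesics has a class $[x]\in\Cc$. Choose a base point $x_j$ on the $j$-th geodesic. Let $u_j(s)$ be a real lift of $u^+$ along it, as a function of arclength, and let $n_j\in\Z$ be its winding number. The \emph{derived period} is
\begin{equation}\label{eq:derived-intro}
I'(f,K)=\sum_j\left(\Big[\int_0^{2\log\varepsilon}u_j(s)\,ds\Big]-n_j[x_j]\right)\in\Cc,
\end{equation}
where the first bracket maps $\R$ onto the circle in $\Cc$. If $E$ has root number $-1$, then $L(E/K,s)$ vanishes to order at least two at $s=1$.

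\begin{example}
If $K$ has narrow class number one, then $\Cc=\R/\Z\log\varepsilon$ and there is a single geodesic. If its winding number is zero, then $I'(f,K)$ is the integral of a real lift of $u^+$ over this geodesic.
\end{example}

Suppose that $E(\Q)$ and $E(K)^-$ have rank one, with generators $P^+$ and $P^-$ modulo torsion. The conjecture of Bertolini and Darmon expresses $I'(f,K)$ through $\langle P^+,P^-\rangle$ and the square root of the order of $\Sha(E/K)$. We do not follow their normalization of the periods and of the circle. In ours, the expected formula is, after clearing denominators,
\begin{equation}\label{eq:conj}
I'(f,K)=\pm\frac{2c_\Phi\sqrt{\#\Sha(E/K)}\,\prod_{p\mid N}c_p}{[E(K):\Z P^++\Z P^-]}\,\langle P^+,P^-\rangle ,
\end{equation}
where the $c_p$ are the Tamagawa numbers. The conjecture was tested numerically in \cite{BD04}, and we know of no earlier proof of it, even modulo torsion.

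Our first result proves it up to bounded torsion. If $L(E/K,s)$ has a double zero at $s=1$, then $E(\Q)$ and $E(K)^-$ have rank one by \cite{GZ86,Kol90}. In this case we put
\[
n_K=\frac{c_\Phi}{\Omega^+}\left(\frac{\sqrt D\,L''(E/K,1)}{2\,\hat h(P^+)\hat h(P^-)}\right)^{1/2},
\]
where $\hat h$ is the N\'eron--Tate height over $K$, normalized as in the Birch and Swinnerton-Dyer conjecture.

\begin{theorem}\label{thm:bsd}
Let $E/\Q$ have root number $-1$. There is a positive integer $M$, depending only on $E$ and $\Phi$, such that the following holds for every real quadratic field $K$ in which all primes dividing $N$ split.
\begin{enumerate}
\item If $\ord_{s=1}L(E/K,s)=2$, then $Mn_K\in\Z$ and
\[
M\cdot I'(f,K)=\pm\langle P^+,Mn_KP^-\rangle\quad\text{in }\Cc .
\]
\item If $\ord_{s=1}L(E/K,s)>2$, then $M\cdot I'(f,K)=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The Birch and Swinnerton-Dyer formula for $E/K$ says exactly that $n_K$ is the coefficient in \eqref{eq:conj}. By \cite{Mil72} it follows from the formula for $E$ and its twist $E^D$ over $\Q$, which in analytic rank one is the main result of the preprint \cite{OAI26}. Our proofs do not use that preprint.
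\item We do not remove the factor $M$, so an error of order dividing $M$ remains open.
\item The theorem includes an identity in the ideal class group, whose left side is $-M\sum_j n_j[x_j]$. Refined conjectures for derivatives of this kind go back to \cite{Dar94}.
\item If the root number is $+1$ and $\sum_jn_j=0$, then $I'(f,K)$ has bounded order by symmetry. See Remark \ref{rmk:plus}.
\end{enumerate}
\end{remark}

Our second result concerns Heegner points. Write $D=\Delta_1\Delta_2$ with coprime fundamental discriminants $\Delta_i$, let $\chi$ be the associated genus character, and put $H=\Q(\sqrt{\Delta_1},\sqrt{\Delta_2})$. Let $\delta$ be an odd fundamental discriminant prime to $N\Delta_1$. Here $1$ counts as a fundamental discriminant. We assume that
\begin{equation}\label{eq:heegner}
d_i:=\delta\Delta_i<0\quad\text{and all primes dividing $N$ split in }k_i:=\Q(\sqrt{d_i})\qquad(i=1,2).
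\end{equation}
Let $P_i\in E(\Q(\sqrt{\Delta_i}))$ be the twisted Heegner point of discriminant $d_i$ defined in Section \ref{subsec:heegner}. Let $2w_i$ be the number of units in the order of discriminant $d_i$, and put $w=w_1w_2$, a divisor of $6$. With $\sigma=\sgn\Delta_1$, define $I'(f,\chi)$ as in \eqref{eq:derived-intro}, using $u^\sigma$ and weighting the geodesics by $\chi$. Finally put
\[
\Lc_\delta=c_\Phi\,\Omega^\sigma\sqrt{|\delta|}\,L(E^\delta,1)/\vol(E),
\]
where $\vol(E)$ is the covolume of the period lattice of $\omega_E$.

\begin{theorem}\label{thm:gkz}
Let $E/\Q$ be any elliptic curve, and assume \eqref{eq:heegner}. There is a positive integer $M_\delta$, depending only on $E$, $\Phi$ and $\delta$, such that $M_\delta\Lc_\delta\in\Z$ and
\[
\langle P_1,M_\delta P_2\rangle_H=\pm\,2w[H:K]\,M_\delta\Lc_\delta\cdot I'(f,\chi)\quad\text{in }\Cc .
\]
Here $\langle\cdot,\cdot\rangle_H$ is the Mazur--Tate pairing over $H$ followed by the norm to $K$.
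\end{theorem}

For $\delta=1$ the discriminants $d_1,d_2$ are coprime, and this is the circle analogue of the formula of Gross, Kohnen and Zagier \cite{GKZ87}. Such an analogue is conjectured in \cite[Section 5]{BD04}. Theorem \ref{thm:bsd} comes from the case $\Delta_1=1$, where $d_1$ divides $d_2$.

Both sides of Theorem \ref{thm:gkz} are computed as sums over the elements $\mu\in K$ with prescribed difference $\mu-\mu'$. On the left, the $\mu$ of positive norm give the CM values of the Green function, and those of negative norm give the finite intersections. On the right, we cut $u^\sigma$ along a modular symbol and expand the resulting real function in a Poincar\'e series. The $\mu$ of positive norm then come from disjoint pairs of geodesics, and those of negative norm from the boundary terms at crossings. The two sums agree term by term.

The local heights are computed by the methods of \cite{GZ85,GZ86,GKZ87}. To tell a prime of $K$ from its conjugate we use the $K$-valued degree and the reflex prime of Howard and Yang \cite{HY12}. The comparison follows the pattern of Jacquet's relative trace formula \cite{Jac86}, which Howard and Shnidman \cite{HS19} applied to two different tori over function fields. For principal higher Green functions, logarithms of elements of $K$ were obtained by Li \cite{Li22} from theta integrals with a logarithmic weight; see also \cite{BLY22}.

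Section \ref{sec:prelim} contains the definitions and a local matching identity. In Section \ref{sec:heights} we compute the pairing of Heegner divisors. In Section \ref{sec:periods} we compute the derived periods, prove the two theorems, and check the intersection formula in an example.

\section{Preliminaries}\label{sec:prelim}

We regard $K$ as a subfield of $\R$ and write $\alpha\mapsto\alpha'$ for its conjugation. We write $\chi_\delta$ for the quadratic Dirichlet character of discriminant $\delta$ and $(\cdot,\cdot)_\ell$ for the Hilbert symbol. We assume \eqref{eq:heegner} and put
\[
\theta=|\delta|\sqrt D=\sqrt{d_1d_2}.
\]

\subsection{The circle pairing}
Let $I_K$ be the group of fractional ideals of $K$. The group $\Cc$ is the quotient of $I_K\times\R$ by the elements $((\alpha),-\log|\alpha/\alpha'|)$ with $\alpha\in K^\times$. We write it additively, and denote by $[\af]$ and $[x]$ the classes of an ideal and of a real number. Thus
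\[
[(\alpha)]=[\log|\alpha/\alpha'|],\qquad[\af']=-[\af],\qquad[2\log\varepsilon]=0 .
\]

Let $a,b$ be divisors of degree zero with disjoint supports on a smooth projective curve over $H$. We normalize the local N\'eron symbols \cite{Gro86a}, over $\C$ and at a prime $\Pf$ of $H$, by
\[
G(a,\operatorname{div}g)=\log|g(a)|,\qquad i_\Pf(a,\operatorname{div}g)=\ord_\Pf g(a).
\]
The rational number $i_\Pf(a,b)$ is an intersection number on a regular model, corrected by a vertical divisor. If all $i_\Pf(a,b)$ are integers, we put
\begin{equation}\label{eq:pairing}
\langle a,b\rangle_H=\Big[\sum_{\iota:H\to\C}\frac{\iota(\theta)}{\theta}\,G(\iota a,\iota b)\Big]-\sum_\Pf i_\Pf(a,b)\,[\Nm_{H/K}\Pf]\in\Cc .
\end{equation}
This vanishes if $a$ or $b$ is principal, so it depends only on the divisor classes. Like the local symbols, it is biadditive and satisfies the projection formula.

On $E$ it is the pairing of Mazur and Tate \cite{MT83}, and for $H=K$ it is the circle pairing $\langle\cdot,\cdot\rangle$. Let $c_E$ be a positive integer that kills the geometric component groups of $E/\Q$. Since $H$ is unramified at the primes dividing $N$, the symbol $\langle P,c_EQ\rangle_H$ is defined for all $P,Q\in E(H)$.

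\subsection{Derived periods}
Let $\Gc$ be the quotient of $I_K\times\R^\times$ by the action $\alpha(\af,r)=(\alpha\af,r\alpha'/\alpha)$ of $K^\times$. Its components are indexed by the narrow ideal classes. Each is an orbit of length $2\log\varepsilon$ of the flow $(\af,r)e^s=(\af,re^s)$, and we give it the measure $ds=dr/|r|$. The class of $x=(\af,r)$ in $\Cc$ is $[x]=[\af]+[\log|r|]$. The genus character is defined on $\Gc$ by $\chi(\af,r)=\chi(\af)$ for $r>0$ and $\chi(\af,r)=\sgn(\Delta_1)\chi(\af)$ for $r<0$.

A non-cuspidal point of $X_0(N)(\C)$ is a homothety class of pairs of lattices $\Lambda\subset\Lambda^*$ in $\C$ with $\Lambda^*/\Lambda\cong\Z/N\Z$. Fix an ideal $\nf$ with $\Oc_K/\nf\cong\Z/N\Z$. The closed geodesics are parametrized by
\[
z:\Gc\to X_0(N)(\C),\qquad z(\af,r)=\big(j_r(\af)\subset j_r(\nf^{-1}\af)\big),\qquad j_r(\alpha)=r\alpha+i\alpha' .
\]
Let $u:X_0(N)(\C)\to\R/\Z$ be continuous. Choose a point $x_j$ in each component of $\Gc$ and a continuous real lift $u_j(s)$ of $u(z(x_je^s))$. With $n_j=u_j(2\log\varepsilon)-u_j(0)$, put
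\[
\Ic_\chi(u)=\sum_j\chi(x_j)\left(\Big[\int_0^{2\log\varepsilon}u_j(s)\,ds\Big]-n_j[x_j]\right).
\]
Replacing $x_j$ by $x_je^{s_0}$ adds $n_js_0$ to the integral, and changing the lift adds a multiple of $2\log\varepsilon$. Hence $\Ic_\chi(u)$ is independent of the choices, and it is additive in $u$. We have $I'(f,\chi)=\Ic_\chi(u^\sigma)$.

\begin{lemma}\label{lem:jump}
Let $U:\Gc\to\R$ be a piecewise continuous lift of $u\circ z$, and let $J(x)\in\Z$ be its jump at $x$ in the direction of the flow. Then
\[
\Ic_\chi(u)=\Big[\int_\Gc\chi\,U\,ds\Big]+\sum_{x\in\Gc}\chi(x)J(x)[x].
\]
\end{lemma}

\begin{proof}
Choose $x_j$ where $U$ is continuous, and let $J_k$ be the jumps at the points $x_je^{s_k}$ with $0<s_k<2\log\varepsilon$. We can take $u_j(s)=U(x_je^s)-\sum_{s_k<s}J_k$. Then $n_j=-\sum_kJ_k$, and $\int u_j\equiv\int U+\sum_kJ_ks_k$ modulo $2\log\varepsilon$.
\end{proof}

\subsection{Heegner divisors}\label{subsec:heegner}
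Let $\Oc_i\subset k_i$ be the order of discriminant $d_i$, and fix $\xi_i\in\Oc_i$ with $\xi_i^2=d_i$. The order $\Oc_1$ is maximal, and $\Oc_2$ has conductor $\gcd(\delta,\Delta_2)$. For each $p\mid N$ choose square roots $b_{i,p}\in\Z_p^\times$ of $d_i$ in such a way that $\nf$ is the kernel of the map $\Oc_K\to\prod_{p\mid N}\Z_p/N\Z_p$ given by $\theta\mapsto b_{1,p}b_{2,p}$. Define $\nf_i\subset\Oc_i$ in the same way by $\xi_i\mapsto b_{i,p}$.

Let $A$ be an elliptic curve over an algebraically closed field of characteristic zero, with an isomorphism $\Oc_i\cong\End(A)$. For $\ell\mid\delta$, the endomorphism $\xi_i$ of $A[\ell]$ is non-zero and nilpotent. So the Weil pairing $\zeta=e_{|\delta|}(x,\xi_ix)$ is a primitive $|\delta|$-th root of unity for suitable $x\in A[\delta]$, and another choice of $x$ raises it to a square power. Therefore
\[
g(A)=\sum_{a\bmod\delta}\chi_\delta(a)\zeta^a,\qquad s(A)=\Lie(\xi_i)/g(A)
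\]
are canonical square roots of $\delta$ and $\Delta_i$. Fix $\sqrt{\Delta_i}\in H$ with $\sqrt{\Delta_1}\sqrt{\Delta_2}=\theta/\delta$, and put
\[
y_i=\sum_A\frac{s(A)}{\sqrt{\Delta_i}}\,(A,A[\nf_i])\in\operatorname{Div}X_0(N),\qquad P_i=\Phi(y_i)\in E(H).
\]
The sum runs over all isomorphism classes, with both values of $\Lie(\xi_i)$. Since $s(A)$ is canonical, the Galois group of $\Q$ acts on $y_i$ by the same sign as on $\sqrt{\Delta_i}$.

A pair $A_1,A_2$ of such curves over the same field determines an embedding $\kappa$ of $K$ into that field and a sign $\gamma$, by
\[
\kappa(\theta)=\Lie(\xi_1)\Lie(\xi_2),\qquad\gamma=g(A_1)g(A_2)/\delta .
\]
For an embedding $\iota$ of $H$, the product of the coefficients of $A_1$ in $\iota y_1$ and of $A_2$ in $\iota y_2$ is
\begin{equation}\label{eq:coefficient}
\gamma\cdot\kappa(\theta)/\iota(\theta).
\end{equation}
If the two roots of unity are related by $\zeta_2=\zeta_1^a$, then $\gamma=\prod_{\ell\mid\delta}\gamma_\ell$ with $\gamma_\ell=\leg a\ell$.

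\begin{lemma}\label{lem:gz}
Suppose that $E$ has root number $-1$ and that $\Delta_1=1$. Then
\[
\hat h(P_i)=2w_i^2c_\Phi^2\sqrt{|d_i|}\;L'(E^{\Delta_i},1)L(E^\delta,1)/\vol(E).
\]
\end{lemma}

\begin{proof}
An $\Oc_i$-linear isogeny of degree $n$ prime to $\delta$ multiplies $g(A)$ by $\chi_\delta(n)$. So the part $Y$ of $y_i$ with one value of $\Lie(\xi_i)$ is, up to sign, the usual Heegner divisor twisted by the character $\chi_\delta\circ\Nm$ of $\operatorname{Pic}(\Oc_i)$. This character is primitive, since its induction $\chi_\delta\oplus\chi_{\Delta_i}$ has conductor $|d_i|$. We have $y_i=Y+\overline Y$ and $\overline Y=\chi_\delta(N)w_NY=w_NY$, where $w_N$ is the Fricke involution. As $f|w_N=f$, it follows that $P_i=2\Phi(Y)$ modulo torsion. The Gross--Zagier formula, in the form \cite[Theorem 1.1]{CST14}, states that
\[
L'(E^{\Delta_i},1)L(E^\delta,1)=\frac{8\pi^2(f,f)}{w_i^2\sqrt{|d_i|}}\cdot\frac{\hat h(\Phi(Y))}{\deg\Phi},\qquad(f,f)=\int_{X_0(N)}|f|^2dx\,dy,
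\]
with the height taken relative to a quadratic field. It remains to use
\begin{equation}\label{eq:volume}
4\pi^2c_\Phi^2(f,f)=\deg\Phi\cdot\vol(E).\qedhere
\end{equation}
\end{proof}

\subsection{A local matching identity}
For $m\ge1$ prime to $N\delta$, let
\[
\Sc_m=\{\mu\in K:\mu-\mu'=m\theta\}.
\]
We always write $\mu=m(t+\theta)/2$ with $t\in\Q$. Let $B_\mu$ be the $\Q$-algebra generated by $\xi_1,\xi_2$ with the relations
\[
\xi_1^2=d_1,\qquad\xi_2^2=d_2,\qquad\xi_1\xi_2+\xi_2\xi_1=2t .
\]
The element $\xi_1\xi_2-t$ anticommutes with $\xi_1$ and has square $t^2-\theta^2$. Hence $B_\mu$ is the quaternion algebra $(d_1,\Nm\mu)$, and it is definite if and only if $\Nm\mu<0$.

For each prime $\ell$ we define two integers. The first, $J_\ell(\mu)$, is zero if $B_\mu$ is ramified at $\ell$. Otherwise write $B_\mu\otimes\Q_\ell=\End(V)$. Then $J_\ell(\mu)$ counts, modulo $\Q_\ell^\times$, the pairs of lattices $\Lambda_1\subset\Lambda_2$ in $V$ of index $\ell^{\ord_\ell m}$ such that $\Lambda_i$ is a free $\Oc_i\otimes\Z_\ell$-module and, if $\ell\mid N$, also $\nf_1^{-1}\Lambda_1=\nf_2^{-1}\Lambda_2$. If $\ell\mid\delta$, then $\Lambda_1=\Lambda_2$, and we count the pair with the sign $\leg{ma_1a_2}{\ell}$. Here $a_i$ is any unit value of the form $\det(x,\xi_ix)$ on $\Lambda_1$, with determinants taken in a basis of $\Lambda_1$.

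For the second, let $\eta$ be the quadratic character of $L=K(\sqrt{d_1})$ over $K$. It is unramified outside $\delta$, and $\eta(\bfr)=\chi(\bfr)\chi_\delta(\Nm\bfr)$. For an invertible integral ideal $\bfr$ of $\Oc_K\otimes\Z_\ell$, put
\[
\chi_\ell(\bfr,\mu)=
\begin{cases}
\eta(\bfr)&\text{if $\ell\nmid\delta$ and $\mu\in\bfr\subset\nf'\otimes\Z_\ell$},\\
(c,d_1)_\ell&\text{if $\ell\mid\delta$ and $\mu+c\in\ell\bfr$ for a generator $c\in\Z_\ell$ of $\Nm\bfr$},\\
0&\text{otherwise}.
\end{cases}
\]
The proof below lists the possible $c$ and shows that this is well defined. We set
\[
\rho_\ell(\mu)=\sum_\bfr\chi_\ell(\bfr,\mu)\in\Z,\qquad
\rho'_\ell(\mu)=\sum_\bfr\chi_\ell(\bfr,\mu)[\bfr]\in\Cc,
\]
and $\rho=\prod_\ell\rho_\ell$, $\rho^{(p)}=\prod_{\ell\ne p}\rho_\ell$.

\begin{proposition}\label{prop:match}
We have $J_\ell(\mu)=\rho_\ell(\mu)$ for every prime $\ell$ and every $\mu\in\Sc_m$.
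\end{proposition}

\begin{proof}
We tensor all rings and ideals with $\Z_\ell$.

\emph{The case $\ell\nmid\delta$.} If $B_\mu$ is ramified, then $\prod_{\lf\mid\ell}\eta_\lf(\mu)=(d_1,\Nm\mu)_\ell=-1$. So $\mu$ has odd valuation at a prime that is inert in $L$, and $\rho_\ell(\mu)=0$.

Suppose that $B_\mu$ is split. We argue as in \cite{HY12}. Identify $L$ with $k_1\otimes k_2$ so that $\theta=\xi_1\otimes\xi_2$. Then $\Oc_L=\Oc_1\otimes\Oc_2$, since both orders are maximal and one is unramified. Let $x_1\otimes x_2$ act on $\End(V)$ by $b\mapsto x_2bx_1$. This module is free with basis $1$, and
\[
\det(x\cdot1)=\tr_{K/\Q}\Big(\frac{\mu}{m\theta}\Nm_{L/K}x\Big)\qquad(x\in L).
\]
Let $\Lambda_i$ be any $\Oc_i$-stable lattices, with generalized index $n=[\Lambda_2:\Lambda_1]\in\ell^\Z$. The endomorphisms that carry $\Lambda_1$ into $\Lambda_2$ and $\nf_1^{-1}\Lambda_1$ into $\nf_2^{-1}\Lambda_2$ form a lattice $\Af^{-1}\cdot1$, for a fractional ideal $\Af$ of $L$. Its dual with respect to $n\det$ is $\nf'^{-1}\Af^{-1}\cdot1$. Indeed, it is self-dual if $\ell\nmid N$. If $\ell\mid N$, it is the Eichler order of level $N$ in eigenbases of $\xi_1$ and $\xi_2$, and $\theta$ acts on the off-diagonal entries by $-b_{1,\ell}b_{2,\ell}$. As $L/K$ is unramified, this gives
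\[
\Nm_{L/K}\Af=(n\mu/m)\,\nf'^{-1}.
\]
So the pair is counted by $J_\ell(\mu)$ if and only if $\Af$ is integral of norm $\mu\nf'^{-1}$.

Replacing $(\Lambda_1,\Lambda_2)$ by $(\af_1\Lambda_1,\af_2^{-1}\Lambda_2)$ multiplies $\Af$ by $\af_1\af_2$. We claim that $(\af_1,\af_2)\mapsto\af_1\af_2\Oc_L$ has kernel generated by $(\ell,\ell^{-1})$, and that its image consists of the ideals with relative norm in $\ell^\Z$. If $k_1$ is split, then $\Oc_L=\Oc_2\times\Oc_2$ and the norm of $(\cf_1,\cf_2)$ is $\cf_1\bar\cf_2$, which gives the claim. The same applies if $k_2$ is split. If both are inert, both groups of ideals are generated by $\ell$. If one is inert and the other is ramified, both are the group of all ideals of the field $L$. In the last two cases the statement about the kernel is clear.

Hence $J_\ell(\mu)$ is the number of integral ideals of norm $\mu\nf'^{-1}$. This number is $\rho_\ell(\mu)$, because $\eta(\nf')=1$.

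\emph{The case $\ell\mid\delta$.} Here $\ell$ is odd and $\ord_\ell d_1=1$. Put $\psi=(\cdot,d_1)_\ell$, so that $\psi(-d_1)=1$. Both sides vanish unless $t\in\Z_\ell$, which we assume.

No ideal $\bfr$ divisible by $\ell$ contributes to $\rho_\ell(\mu)$, since $\mu\notin\ell^2\Oc_K$. If $t$ is a unit, only $\bfr=(1)$ contributes, with $c\equiv-mt/2\pmod\ell$. Now let $\ell\mid t$, so that $\bfr=(1)$ does not contribute. If $\ell$ splits in $K$, there is one term for each $\lf\mid\ell$. It is $\bfr=\lf^{\ord_\lf\mu}$, with $c\in-\mu_\lf(1+\ell\Z_\ell)$, where $\mu_\lf$ is the image of $\mu$ in $K_\lf=\Q_\ell$. If $\ell=\lf^2$, then $\bfr=\lf$ contributes exactly when $\ord_\ell t=1$, with $c\equiv-mt/2\pmod{\ell^2}$. Therefore
\begin{equation}\label{eq:ramified}
\rho_\ell(\mu)=
\begin{cases}
\psi(-2mt)&\text{if $\ell\nmid t$, or if $\ell\mid D$ and $\ord_\ell t=1$},\\
\psi(-\mu_\lf)+\psi(-\mu_{\lf'})&\text{if $\ell\mid t$ and $\ell$ splits in $K$},\\
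0&\text{otherwise}.
\end{cases}
\end{equation}
If $B_\mu$ is ramified, this vanishes: $\psi(\Nm\mu)=-1$, whereas $\Nm\mu$ is a square in the first line.

Suppose that $B_\mu$ is split. Up to scaling there are two $\Oc_1$-stable lattices, $\Lambda$ and $\xi_1\Lambda$. In a basis $x,\xi_1x$ of $\Lambda$ write
\[
\xi_2=\begin{pmatrix}y&d_1\beta\\ \alpha&-y\end{pmatrix},\qquad 2t=d_1(\alpha+\beta),\qquad d_2=y^2+d_1\alpha\beta .
\]
Passing to $\xi_1\Lambda$ exchanges $\alpha$ and $\beta$ and changes the sign of $y$. The identity
\[
\tfrac14d_1^2(\alpha-\beta)^2-d_1y^2=t^2-\theta^2
\]
shows that $y$, $d_1\alpha$ and $d_1\beta$ are integral. Since $d_1\alpha\beta=d_2-y^2$ is integral, so is one of $\alpha,\beta$, say $\alpha$. If $t$ is a unit, then $d_1\beta\equiv2t$, and only $\Lambda$ is stable under $\xi_2$. Its sign is $\leg{-2mt}{\ell}$, as required.

Let $\ell\mid t$, and put $\tau=t/d_1$ and $\vartheta=\theta/d_1$. Now both lattices are stable, $\ell\mid y$, and
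\[
J_\ell(\mu)=\leg{m\alpha}\ell+\leg{m\beta}\ell,\qquad\alpha+\beta=2\tau,\qquad\alpha\beta\equiv\vartheta^2\pmod\ell .
\]
A vanishing symbol corresponds to a lattice that is not free over $\Oc_2$. If $\ell$ is inert in $K$, then $\vartheta^2$ is a non-residue and the sum is zero. If $\ell\mid D$, the sum is $\leg{2m\tau}{\ell}$. If $\ell$ splits, choose $\lf$ so that $\tau+\vartheta_\lf$ is a unit. Then $(\alpha+\vartheta_\lf)^2\equiv2\alpha(\tau+\vartheta_\lf)$, and likewise for $\beta$. So both symbols equal $\psi(-\mu_\lf)$, which is also $\psi(-\mu_{\lf'})$. In all cases we recover \eqref{eq:ramified}.
\end{proof}

\section{The circle pairing of Heegner divisors}\label{sec:heights}

Let $\T$ be the ring of correspondences on $X_0(N)$ spanned by the Hecke correspondences $T_m$ with $m$ prime to $N\delta$. Fix a prime $\ell_0\nmid N\delta$ and put $S=T_{\ell_0}-\ell_0-1$. It has degree zero and kills the cusps $0$ and $\infty$. For $T\in\T$ write $S^2T=\sum_m\lambda_mT_m$, and define
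\begin{align*}
A_m(s)&=\sum_{\mu\in\Sc_m,\ \Nm\mu>0}\sgn(\mu)\,\rho(\mu)\,Q_{s-1}(|t|/\theta),\\
F_{m,p}&=\sum_{\mu\in\Sc_m,\ \Nm\mu<0}\rho^{(p)}(\mu)\,\rho'_p(\mu),\\
\Sigma(T)&=\Big[\lim_{s\to1^+}\sum_m\lambda_mA_m(s)\Big]+\sum_m\lambda_m\sum_{p\text{ split in }K}F_{m,p}\in\Cc .
\end{align*}
Here $Q_{s-1}$ is the Legendre function of the second kind. Only integral $\mu$ contribute, and $A_m(s)$ converges absolutely for $s>1$. By Proposition \ref{prop:match}, a term of $F_{m,p}$ vanishes unless $B_\mu$ is ramified exactly at $p$ and $\infty$. In particular the sum over $p$ is finite.

\begin{proposition}\label{prop:height}
The limit in $\Sigma(T)$ exists, the pairing of $Sy_1$ and $STy_2$ is defined, and
\[
\langle Sy_1,STy_2\rangle_H=-4w[H:K]\,\Sigma(T).
\]
\end{proposition}

\begin{proof}
The two divisors have degree zero, and their supports are disjoint since $k_1\ne k_2$.

\emph{Archimedean places.} By \cite[II, \S2]{GZ86}, the symbol $G$ of two non-cuspidal divisors of degree zero is the limit as $s\to1^+$ of the biadditive extension of
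\[
G_s(z_1,z_2)=-\sum_{g\in\Gamma_0(N)/\pm1}Q_{s-1}(\cosh d(z_1,gz_2)),
\]
where $d$ is the hyperbolic distance. The Hecke correspondences are self-adjoint for $G_s$, so we have to compute $G_s(y_1,T_my_2)$. We use an embedding of $H$ that is the identity on $K$.

For a pair $A_1,A_2$, the terms are indexed by the maps $\phi:H_1(A_1,\Z)\to H_1(A_2,\Z)$ of determinant $m$ that respect the level structures, taken up to sign. Transport $\xi_2$ by $\phi$ and put $2t=\tr(\xi_1\xi_2)$. This defines $\mu\in\Sc_m$. The complex structures $I_1,I_2$ satisfy $\tr(I_1I_2)=-2\cosh d$, and so $t=\kappa(\theta)\cosh d$. Thus $\Nm\mu>0$, and the coefficient \eqref{eq:coefficient} is $\gamma\sgn\mu$.

Since $k_1\cap k_2=\Q$, each isomorphism class of triples $(A_1,A_2,\phi)$ accounts for $w$ terms. A class with invariant $\mu$ exists only if $B_\mu\cong M_2(\Q)$. It is then given by a pair of lattices in $\Q^2$ modulo $\Q^\times$, satisfying the local conditions in the definition of $J_\ell(\mu)$, and one of the two orientations of $\R^2$. The map $\phi$ raises the Weil pairing to the $m$-th power, so $\gamma_\ell$ is the sign used in $J_\ell(\mu)$. Because $\Q$ has class number one, the sum of $\gamma$ over these classes is $2\prod_\ell J_\ell(\mu)=2\rho(\mu)$. Hence
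\begin{equation}\label{eq:arch}
G_s(y_1,T_my_2)=-2wA_m(s).
\end{equation}

\emph{Primes that do not split in $K$.} Some automorphism of $H$ fixes $\Pf$ and is non-trivial on $K$. It acts on $y_1$ and $y_2$ by opposite signs, so $i_\Pf(Sy_1,STy_2)=0$.

\emph{Primes $p$ that split in $K$ and in $k_1$.} These include the primes dividing $N$. The reductions of $A_1$ and $A_2$ are ordinary with different endomorphism algebras, so the closures of our divisors do not meet. If $p\mid N$, the $p$-part of $A_1[\nf_1]$ is \'etale or multiplicative. The point therefore reduces to the smooth locus, on the component through one of the cusps $0,\infty$ \cite[III, \S3]{GZ86}. As $T_{\ell_0}$ preserves the type of this subgroup, $Sy_1$ has degree zero on every component. No vertical correction is needed, and $i_\Pf=0$. Also $F_{m,p}=0$, since $B_\mu$ is split at $p$.

\emph{Primes $p$ that split in $K$ but not in $k_1$.} Now $X_0(N)$ has good reduction and $H$ is unramified at $p$. In particular $i_\Pf$ is an integer. Fix $\iota:H\to\overline\Q_p$, inducing $\Pf$ and a prime $\pf$ of $K$. We claim that the intersection number on the smooth model satisfies
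\begin{equation}\label{eq:finite}
(y_1\cdot T_my_2)_\Pf\,[\pf]=2wF_{m,p}.
\end{equation}

The field $k=\Q_p(\sqrt{d_1})=\Q_p(\sqrt{d_2})$ has ramification index $e=2$ if $p\mid\delta$, and $e=1$ otherwise. Both $\Oc_i$ are maximal at $p$. Let $W$ be the ring of integers of the completed maximal unramified extension of $k$, and let $\varpi$ be a uniformizer of $k$. We use three known facts.
\begin{enumerate}
\item[(a)] The curves $A_i$ have good models over $W$. They correspond bijectively to elliptic curves over $\overline\F_p$ with an optimal action of $\Oc_i$, together with one of the $e$ lifts to $W$ of the action on the Lie algebra. Their formal groups are Lubin--Tate groups for $k$ \cite{Gro86b}.
\item[(b)] For the corresponding sections $x_i$ of $X_0(N)$, and with $\ord p=1$,
\[
(x_1\cdot T_mx_2)=\frac1{2e}\sum_{n\ge1}\#\{\text{isogenies $x_1\to x_2$ of degree $m$ over }W/\varpi^n\}.
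\]
See \cite[III, \S4]{GZ86}, \cite{GKZ87} and \cite{Con04}.
\item[(c)] Let $\Oc_B$ be the maximal order of the quaternion division algebra over $\Q_p$. The endomorphism ring of the Lubin--Tate group over $W/\varpi^n$ is $\Oc_k+\varpi^{n-1}\Oc_B$ \cite[Proposition 3.3]{Gro86b}.
\end{enumerate}

An isogeny $\phi$ of degree $m$ between the reductions defines $t$ and $\mu$ as before, and an isomorphism of $B_\mu$ with the endomorphism algebra of a supersingular curve. Conversely, suppose that $B_\mu$ is ramified exactly at $p$ and $\infty$. Then a supersingular curve with an action of $B_\mu$ is unique up to quasi-isogeny, and its automorphism group in this category is $\Q^\times$. A triple $(A_1,A_2,\phi)$ over $\overline\F_p$ is described by the pairs of Tate modules for $\ell\ne p$, and by the height at $p$ of a quasi-isogeny to $A_1$. Multiplication by $p$ changes this height by two. So the number of classes of triples, counted with the signs $\prod_{\ell\ne p}\gamma_\ell$, is $2\rho^{(p)}(\mu)$. Each class again accounts for $w$ pairs $\pm\phi$.

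Fix such a triple and lifts $A_1,A_2$ to $W$. Choose an isomorphism $\Psi:A_1[p^\infty]\to A_2[p^\infty]$ over $W$. It is $\Oc_k$-linear, and it raises the Weil pairing to a power $\deg\Psi\in\Z_p^\times$. Write $\phi=\phi_++\phi_-=\Psi\circ(x_++x_-)$, where $x_+\in\Oc_k$ and $x_-\in\Oc_B$ is conjugate linear. Then $mt=\kappa(\theta)(\deg\phi_+-\deg\phi_-)$ and $m=\deg\phi_++\deg\phi_-$, so
\begin{equation}\label{eq:degrees}
\deg\phi_+=\kappa(\mu/\theta),\qquad\deg\phi_-=-\kappa(\mu'/\theta).
\end{equation}
The conjugate linear part of $\Oc_B$ is generated over $\Oc_k$ by an element whose norm has valuation $2-e$. By (b) and (c), the pair $\pm\phi$ therefore contributes $(1+\ord_p\deg\phi_-)/2$ to the intersection number. Let $\pf_\kappa$ be the prime of $K$ induced by $\kappa$. The factor $\kappa(\theta)/\iota(\theta)$ in \eqref{eq:coefficient} turns $[\pf]$ into $[\pf_\kappa]$. Thus \eqref{eq:finite} follows if we show that
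\begin{equation}\label{eq:lifts}
\sum_{\text{lifts}}\gamma_p\,\frac{1+\ord_p\deg\phi_-}{2}\,[\pf_\kappa]=\rho'_p(\mu).
\end{equation}
Here $\gamma_p=1$ if $p\nmid\delta$, and the coefficients of $[\pf]=-[\pf']$ are added before passing to $\Cc$.

If $e=1$, there is one pair of lifts. By \eqref{eq:degrees}, $\mu$ has even valuation $\ge0$ at $\pf_\kappa$ and odd valuation $n\ge1$ at $\qf=\pf_\kappa'$. Hence
\[
\rho_p'(\mu)=\sum_{j=0}^n(-1)^jj\,[\qf]=\frac{n+1}2[\pf_\kappa],
\]
which is \eqref{eq:lifts}.

If $e=2$, there are four pairs of lifts, two for each $\kappa$. Put $\psi=(\cdot,d_1)_p$. We have $\Psi^{-1}\xi_2\Psi=(\kappa(\theta)/d_1)\xi_1$, and $\psi(\deg\Psi)=\psi(\deg\phi_+)$. By \eqref{eq:degrees},
\[
\gamma_p=\psi\big(\deg\Psi\cdot\kappa(\theta)/d_1\big)=\psi(-\kappa(\mu)).
\]
So the left side of \eqref{eq:lifts} is $\sum_\kappa\psi(-\kappa(\mu))\ord_p(\kappa(\mu'))[\pf_\kappa]$. Since $\psi(\Nm\mu)=-1$ and $[\pf_\kappa]=-[\pf_\kappa']$, this equals $\sum_{\lf\mid p}\psi(-\mu_\lf)\ord_\lf(\mu)[\lf]$. By the list of ideals preceding \eqref{eq:ramified}, this is $\rho_p'(\mu)$. We have proved \eqref{eq:finite}.

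\emph{Conclusion.} The local symbols at a place of $H$ depend only on the place of $K$ below it, and they change sign when that place is conjugated. So \eqref{eq:arch} and \eqref{eq:finite} both enter \eqref{eq:pairing} with the factor $2[H:K]$. Summing over $m$ with the coefficients $\lambda_m$ proves the proposition.
\end{proof}

\section{Derived periods of harmonic maps}\label{sec:periods}

In this section we attach to $T\in\T$ a harmonic map $u_T:X_0(N)(\C)\to\R/\Z$ whose derived period is $2\Sigma(T)$. The theorems then follow by projecting to $E$.

\subsection{A Poincar\'e series with jumps}
For $s>1$ let $h_s$ be the odd function on $\R$ given for $x>0$ by
\[
h_s(x)=C_s\int_0^\infty\big(x+\sqrt{1+x^2}\cosh v\big)^{-s}dv,
\]
with $C_s$ chosen so that $h_s(0^+)=1/2$. On $(0,\infty)$ it is a multiple of $Q_{s-1}(ix)$. It is decreasing there, it is $O(x^{-s})$, and it satisfies
\begin{equation}\label{eq:ode}
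\big((1+x^2)h_s'\big)'=s(s-1)h_s .
\end{equation}
Moreover $h_s-\frac12\sgn$ is continuously differentiable on $\R$.

\begin{lemma}\label{lem:integral}
For $a>0$ we have $\int_\R h_s(a\cosh v)\,dv=Q_{s-1}(\sqrt{1+a^2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, the function $k(a,v)=h_s(a\cosh v)$ satisfies
\[
(1+a^2)\,\partial_a^2k+(2a+a^{-1})\,\partial_ak=s(s-1)k+a^{-2}\partial_v^2k .
\]
So the integral solves Legendre's equation in the variable $\sqrt{1+a^2}$. It tends to zero as $a\to\infty$, and is therefore a multiple of $Q_{s-1}(\sqrt{1+a^2})$. Both functions are asymptotic to $-\log a$ as $a\to0$.
\end{proof}

For $m$ prime to $N\delta$ we define
\begin{equation}\label{eq:poincare}
U_{m,s}(\Lambda\subset\Lambda^*)=\sum_{\pm(v_1,v_2)}\chi_\delta(a)\,h_s\!\left(\frac{\re(\bar v_1v_2)}{\im(\bar v_1v_2)}\right).
\end{equation}
The sum runs over the pairs, up to a common sign, that satisfy
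\[
v_1\in N\Lambda^*,\qquad\im(\bar v_1v_2)=m|\delta|\vol(\C/\Lambda),\qquad v_2+av_1\in\delta\Lambda\ \text{ for some }a\in\Z .
\]
The vectors $v_1$ and $(v_2+av_1)/\delta$ span a sublattice of index $m$ in $\Lambda$. Hence $a$ is unique modulo $\delta$, and $U_{m,s}=T_mU_{1,s}$.

For $m=1$, $\Lambda=\Z+\Z z$ and $\Lambda^*=\frac1N\Z+\Z z$, the terms with $v_1=1$ are $\chi_\delta(a)h_s((x-a/|\delta|)/y)$, where $z=x+iy$. The other terms are their translates under $\Gamma_0(N)$. So $U_{m,s}$ jumps along the chain $T_m\mathcal W$, where
\[
\mathcal W=\sum_{a\bmod\delta}\chi_\delta(a)\,\{a/|\delta|,\infty\}
\]
is a sum of geodesics between cusps. Away from its jump, each term is an eigenfunction of the non-negative hyperbolic Laplacian $\boldsymbol\Delta$ with eigenvalue $s(1-s)$, by \eqref{eq:ode}.

\begin{lemma}\label{lem:bounded}
For $s>1$ the series \eqref{eq:poincare} converges absolutely and locally uniformly, and $U_{m,s}$ is bounded.
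\end{lemma}

\begin{proof}
We may assume that $\Lambda=\Z+\Z z$ with $y\ge\sqrt3/2$. Write $v_i=a_iz+b_i$, so that $b_1a_2-a_1b_2=m|\delta|$. Each term is $O(y^s|v_1v_2|^{-s})$. Fix $a_1,a_2\ne0$. Then $|v_1v_2|\gg|a_1a_2|\,|z+b_1/a_1|^2$, and $b_1/a_1$ lies in a progression of step at least $1/(m|\delta|)$. So the terms with $a_1a_2\ne0$ contribute $O(y^{1-s})$ in total.

The terms with $a_1a_2=0$ form a bounded number of sums $\pm\sum_{n\in\Z}h_s(\alpha(n+\beta))$ with $\alpha>0$. Each is at most $1/2$ in absolute value, because $h_s$ is odd and decreasing on $(0,\infty)$.
\end{proof}

The cusps $a/|\delta|$ are equivalent to $0$, so $ST\mathcal W$ is a cycle on $X_0(N)(\C)$. Its current of integration differs from the Poincar\'e dual harmonic form by an exact current. Hence there is a bounded real function $U^0$ with the same jumps as $STU_{1,s}$, which is locally on $X_0(N)(\C)$ the sum of a harmonic function and an integer-valued step function. Put
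\[
U=SU^0,\qquad u_T=U\bmod\Z .
\]
Then $U$ has mean zero for the hyperbolic measure, and $u_T$ is a smooth map with $u_T(\infty)=0$. The form $du_T$ is harmonic. By Stokes' theorem,
\begin{equation}\label{eq:dual}
\int_{X_0(N)}du_T\wedge\beta=\pm\int_{S^2T\mathcal W}\beta
\end{equation}
for all closed $1$-forms $\beta$, with a fixed sign.

\begin{lemma}\label{lem:limit}
Let $U_s=\sum_m\lambda_mU_{m,s}$. As $s\to1^+$, the difference $U_s-U$ tends to zero locally uniformly away from the cusps.
\end{lemma}

\begin{proof}
The jumps cancel, so $U_s-U$ extends to a bounded function of class $C^1$. In the sense of distributions, $\boldsymbol\Delta(U_s-U)=-s(s-1)U_s$. The Laplacian of the complete orbifold $Y_0(N)(\C)$ is essentially self-adjoint, and so
\[
U_s-U=-s(s-1)\big(\boldsymbol\Delta+s(s-1)\big)^{-1}U\quad\text{in }L^2 .
\]
The function $U$ is orthogonal to the constants, which form the kernel of $\boldsymbol\Delta$. By the spectral theorem $U_s-U\to0$ in $L^2$, and then $\boldsymbol\Delta(U_s-U)\to0$ in $L^2$ too. Elliptic regularity and the Sobolev embedding in dimension two finish the proof.
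\end{proof}

\begin{proposition}\label{prop:period}
We have $\Ic_\chi(u_T)=2\,\Sigma(T)$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:jump} to $U\circ z$. By Lemma \ref{lem:limit}, it suffices to compute the integral and the jumps of each $U_{m,s}\circ z$.

At $z(\af,r)$ write $v_i=j_r(\alpha_i)$ with $\alpha_i\in\af$. Every $K^\times$-orbit of tuples $(\af,r,\pm(\alpha_1,\alpha_2))$ has a unique representative with $\alpha_1=1$. For this representative put
\[
\bfr=\af^{-1},\qquad\alpha_2=\sgn(r)\,\mu'/\Nm\bfr .
\]
We have $\im(\bar v_1v_2)=r(\alpha_2'-\alpha_2)$, and $j_r(\af)$ has covolume $|r|\sqrt D\Nm\af$. So the summation conditions in \eqref{eq:poincare} become
\[
\bfr\subset\nf',\qquad\mu\in\Sc_m,\qquad\sgn(r)\mu+a\Nm\bfr\in\delta\bfr ,
\]
and the argument of $h_s$ is
\begin{equation}\label{eq:argument}
\sgn(r)\,\frac{|r|\mu'+|r|^{-1}\mu}{m\theta}.
\end{equation}
Changing the sign of $r$ multiplies $\chi(\af,r)$ by $\sgn\Delta_1$, the weight $\chi_\delta(a)$ by $\sgn\delta$, and the value of $h_s$ by $-1$. The product of these signs is $+1$. We may therefore restrict to $r>0$ and multiply by two.

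For $r>0$, take $c=a\Nm\bfr$ in the definition of $\chi_\ell$. The product formula $\prod_\ell(\Nm\bfr,\delta)_\ell=1$ shows that the weight of $(\bfr,\mu)$ is
\[
\chi(\bfr)\chi_\delta(a)=\prod_\ell\chi_\ell(\bfr\otimes\Z_\ell,\mu)=:\chi(\bfr,\mu).
\]
Here we used that the $\ell$-part of $\chi(\bfr)$ is $(c,\Delta_1)_\ell$ for $\ell\mid\delta$. It follows that
\[
\sum_\bfr\chi(\bfr,\mu)=\rho(\mu),\qquad\sum_\bfr\chi(\bfr,\mu)[\bfr]=\sum_p\rho^{(p)}(\mu)\rho'_p(\mu).
\]

Put $r=|\mu/\mu'|^{1/2}e^v$. If $\Nm\mu>0$, then \eqref{eq:argument} equals $\sgn(\mu)\sqrt{t^2/\theta^2-1}\,\cosh v$. There is no jump, and by Lemma \ref{lem:integral} the integral is $\sgn(\mu)Q_{s-1}(|t|/\theta)$. If $\Nm\mu<0$, then $\mu>0>\mu'$, and \eqref{eq:argument} is a negative multiple of $\sinh v$. The integral vanishes, and there is a jump by $-1$ at $v=0$. This point has the class $-[\bfr]+[\frac12\log|\mu/\mu'|]$.

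Hence $\int_\Gc\chi\cdot(U_{m,s}\circ z)=2A_m(s)$, and the jumps contribute
\[
2\sum_{\mu\in\Sc_m,\ \Nm\mu<0}\ \sum_\bfr\chi(\bfr,\mu)\Big([\bfr]-\big[\tfrac12\log|\mu/\mu'|\big]\Big).
\]
For these $\mu$ the algebra $B_\mu$ is definite, hence ramified at a finite prime, and so $\rho(\mu)=0$. The logarithms drop out and we are left with $2\sum_pF_{m,p}$. If $p$ does not split in $K$, then $2[\pf]=0$ for $\pf\mid p$, and $2F_{m,p}=0$. This proves the proposition.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:bsd} and \ref{thm:gkz}}
Propositions \ref{prop:height} and \ref{prop:period} give the following exact identity on $X_0(N)$.

\begin{theorem}\label{thm:main}
For every $T\in\T$ we have
\[
\langle Sy_1,STy_2\rangle_H=-2w[H:K]\,\Ic_\chi(u_T).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:gkz}]
By strong multiplicity one, some $T\in\T$ acts on $S_2(\Gamma_0(N))$ as $n\deg\Phi$ times the projection to $\C f$, where $n$ is a positive multiple of $c_E$. On the Jacobian it acts as $n\Phi^*\Phi_*$. The correspondence $S$ acts on $f$ and on $E$ by $-\nu$, where $\nu=\#E(\F_{\ell_0})$. With $M_\delta=n\nu^2$, the projection formula gives
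\[
\langle Sy_1,STy_2\rangle_H=\langle P_1,M_\delta P_2\rangle_H .
\]

By \eqref{eq:dual} we have $du_T=\re(b\,\omega_f)$ for some $b\in\C$. Take $\beta=\omega_f$ in \eqref{eq:dual}. Since $\int_{\mathcal W}\omega_f=-\sqrt\delta\,L(E^\delta,1)$, we find
\[
4\pi^2i\,\bar b\,(f,f)=\pm M_\delta\deg\Phi\cdot\sqrt\delta\,L(E^\delta,1).
\]
So $b$ is real if $\delta<0$ and purely imaginary if $\delta>0$. Using \eqref{eq:volume}, we obtain
\[
du_T=\pm M_\delta\Lc_\delta\,du^\sigma .
\]
Both $du_T$ and $du^\sigma\ne0$ have integral periods, so $\Lc_\delta$ is rational. After replacing $T$ by a multiple we may assume that $M_\delta\Lc_\delta\in\Z$. Then $u_T=\pm M_\delta\Lc_\delta\,u^\sigma$, as both maps vanish at $\infty$. The formula now follows from Theorem \ref{thm:main}. The choices of $\ell_0$ and $T$ involve only $E$, $\Phi$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bsd}]
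Since $E$ has root number $-1$, there is by \cite{BFH90} a fundamental discriminant $\delta<0$ such that all primes dividing $2N$ split in $\Q(\sqrt\delta)$ and $L(E^\delta,1)\ne0$. We fix it and put
\[
M=12\cdot2520\cdot M_\delta|\Lc_\delta| .
\]
For every $K$ as in the theorem, the data $\Delta_1=1$, $\Delta_2=D$ and $\delta$ satisfy our hypotheses, because $\delta$ need not be prime to $\Delta_2$. We have $H=K$, $P_1\in E(\Q)$ and $P_2\in E(K)^-\cong E^D(\Q)$. By Mazur's theorem \cite{Maz77}, the torsion of these two groups is killed by $2520$. Multiplying Theorem \ref{thm:gkz} by the integer $M'=2520\cdot6/w$ gives
\begin{equation}\label{eq:last}
M\cdot I'(f,K)=\pm M'\langle P_1,M_\delta P_2\rangle .
\end{equation}

Both factors of $L(E/K,s)=L(E,s)L(E^D,s)$ have sign $-1$. If the order of vanishing exceeds two, then $P_1$ or $P_2$ is torsion by Lemma \ref{lem:gz}, and the right side of \eqref{eq:last} is zero. This proves (2).

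If the order is two, write $P_1=a_1P^+$ and $P_2=a_2P^-$ modulo torsion. We have $\sqrt{d_1d_2}=|\delta|\sqrt D$ and $L''(E/K,1)=2L'(E,1)L'(E^D,1)$. So Lemma \ref{lem:gz} gives
\[
a_1^2a_2^2\,\hat h(P^+)\hat h(P^-)=(2w\Lc_\delta)^2\Big(\frac{c_\Phi}{\Omega^+}\Big)^2\frac{\sqrt D\,L''(E/K,1)}2 .
\]
In other words $|a_1a_2|=2w|\Lc_\delta|\,n_K$. Hence $Mn_K=M'M_\delta|a_1a_2|$ is an integer divisible by $c_E$, and \eqref{eq:last} is the identity in (1).
\end{proof}

\begin{remark}\label{rmk:plus}
We have $w_Nz(\af,r)=z(\nf'^{-1}\af',-1/r)$. This involution of $\Gc$ reverses the flow and sends $[x]$ to $[\nf]-[x]$. For the trivial character it follows that $\Ic_1(u\circ w_N)=\Ic_1(u)+(\sum_jn_j)[\nf]$. If $E$ has root number $+1$, then $u^+\circ w_N=u^+(0)-u^+$, and $u^+(0)$ has finite order $n$ by the Manin--Drinfeld theorem. So $2n\,I'(f,K)=0$ whenever $\sum_jn_j=0$.
\end{remark}

\subsection{Example: The discriminants $-3$ and $-15$}
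The signs and multiplicities in \eqref{eq:finite} can be checked on the $j$-line. Take $N=m=1$, $\Delta_1=1$, $\Delta_2=5$ and $\delta=-3$. Then $\theta=3\sqrt5$ and $w=3$. Up to a common sign,
\[
y_1=2\,(0),\qquad y_2=2\,(j)-2\,(j'),\qquad j=\tfrac12\big(-191025+85995\sqrt5\big).
\]
The integral $\mu\in\Sc_1$ of negative norm have $t=\pm1,\pm3,\pm5$, with norms $-11,-9,-5$. The only split prime that occurs is $11$. Put $\pf=\big((1-3\sqrt5)/2\big)$. For $t=\pm1$ we find $\rho_3(\mu)=\pm1$ and $\rho'_{11}(\mu)=\pm[\pf]$, so $F_{1,11}=2[\pf]$. Thus \eqref{eq:finite} predicts that $4\ord_\pf(j/j')=12$.

Indeed $jj'=-(3^2\cdot5\cdot11)^3$, and the congruence $\sqrt5\equiv4\pmod\pf$ shows that $\pf$ divides $j$ but not $j'$.

\end{document}
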